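# Leray's flux problem in three dimensions without symmetry: generic domains and Navier slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray's problem asks whether the steady Navier–Stokes equations in a bounded domain are solvable for all boundary velocities with zero total flux. In three dimensions, the known results require symmetry or a restriction on the fluxes. We prove that the answer is positive in a Baire-generic three-dimensional domain with continuous boundary, simultaneously for all viscosities and all energy-class data. We also solve the problem in every smooth domain under the Navier slip condition, provided the friction dominates the curvature. For the no-slip condition in an arbitrary prescribed smooth domain, we show that the a priori bound can fail only through concentration of dissipation in Kato's boundary layer.

## 1. The problem and the results

Let $D\subset\mathbb R^3$ be a bounded domain and let $\nu>0$. Consider

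$$-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \operatorname{div}u=0\ \text{ in }D,\qquad u=A\ \text{ on }\partial D. \tag{1}$$

By *data* we mean $f\in H^{-1}(\mathbb R^3)$ and $A\in H^1(\mathbb R^3)$ with $\operatorname{div}A=0$ in $D$. On a Lipschitz domain, the traces of such $A$ are exactly the fields in $H^{1/2}(\partial D)$ with zero total flux. The fluxes through the individual boundary components are otherwise arbitrary.

Put $V(D)=\{w\in H^1_0(D):\operatorname{div}w=0\}$. A *weak solution* is a field $u\in A+V(D)$ such that

$$\int_D\nu\nabla u:\nabla\varphi-u\otimes u:\nabla\varphi=\langle f,\varphi\rangle\qquad\text{for all }\varphi\in V(D).$$

### Previous results

Leray [1] proved existence when the flux through every boundary component vanishes. Small fluxes are also allowed; see [2, 3].

Korobkov, Pileckas and Russo treated large fluxes for certain axisymmetric configurations [4]. They then solved the problem for all planar domains, and for all axisymmetric domains with axisymmetric data, assuming a $C^2$ boundary [5]. Zhang [6] recently extended this to Lipschitz boundaries and energy-class data in the same two classes. For other symmetry classes see [7, 8]. Galdi and Yamamoto [9] solved the planar problem with Navier slip when the friction is large compared with the curvature.

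To my knowledge, no three-dimensional domain with a cavity was known in which (1) is solvable for all data.

### New results

Fix a bounded $C^\infty$ domain $\Omega\subset\mathbb R^3$ with any number of boundary components. Write $\Sigma=\partial\Omega$, and let $n$ be the outer normal. Choose $s_0>0$ so that $(y,s)\mapsto y-sn(y)$ gives coordinates on a collar $\Sigma\times(-2s_0,2s_0)$. For $h$ in the Baire space

$$\mathcal H=\{h\in C(\Sigma):\|h\|_\infty<s_0\},$$

let $\Omega_h$ be the domain that agrees with $\Omega$ outside the collar and equals $\{s>h(y)\}$ inside it. It is homeomorphic to $\Omega$.

**Theorem A (no-slip, generic domains).**

1. *There is a dense $G_\delta$ set of $h\in\mathcal H$ for which problem (1) in $\Omega_h$ has a weak solution for every $\nu>0$ and all data.*
2. *For each $m$ there is an open dense set of $h\in\mathcal H$ for which (1) in $\Omega_h$ is solvable for all data with $\|A\|_{H^1}\le m\nu$ and $\|f\|_{H^{-1}}\le m\nu^2$. In particular, this holds for a dense set of $C^\infty$ domains.*

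Next, replace the boundary condition on $\Sigma$ by Navier's condition

$$(u-A)\cdot n=0,\qquad \big[2\nu(\mathbb Du)n+\beta(u-A)\big]_{\rm tan}=0, \tag{2}$$

where $\mathbb Du$ is the symmetric gradient. Put $W=\{w\in H^1(\Omega):\operatorname{div}w=0,\ w\cdot n=0\}$. A weak solution is a field $u\in A+W$ such that

$$\int_\Omega 2\nu\,\mathbb Du:\mathbb D\varphi+(u\cdot\nabla)u\cdot\varphi+\int_\Sigma\beta(u-A)\cdot\varphi=\langle f,\varphi\rangle\qquad\text{for all }\varphi\in W.$$

Let $\kappa_1,\kappa_2$ be the principal curvatures of $\Sigma$, taken positive when $\Omega$ is a ball.

**Theorem B (Navier slip, every smooth domain).** *Let $\beta\in L^\infty(\Sigma)$ satisfy $\beta\ge2\nu\max(\kappa_1,\kappa_2,0)$. Then the problem with condition (2) has a weak solution for every solenoidal $A\in H^1(\Omega)$ and every $f\in W'$.*

The condition on $\beta$ does not involve the data. It allows every sufficiently small positive slip length $\nu/\beta$.

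Write $d=\operatorname{dist}(\cdot,\Sigma)$.

**Theorem C (no-slip, every smooth domain).** *Every weak solution of (1) in $\Omega$ satisfies*

$$\int_\Omega|\nabla u|^2\le C\Big(\delta^{-2}+\int_{\{d<\delta\}}|\nabla u|^2\Big),\qquad 0<\delta\le\delta_0(\Omega),$$

*where $C$ depends only on $\Omega$, $\nu$ and bounds for $\|A\|_{H^1}$ and $\|f\|_{H^{-1}}$.*

Thus, if $\|\nabla u\|_2$ is large, a fixed fraction of the dissipation lies within distance $\sqrt{2C}/\|\nabla u\|_2$ of the wall. This is the scale of Kato's layer [10]. I do not exclude such concentration, so the no-slip problem in an arbitrary *prescribed* smooth domain is not settled here.

### Method

We test the equations with $X=\theta u+\nu\nabla\theta$, where $\theta>0$ is chosen to make $X$ solenoidal and tangent to $\Sigma$. The convective term cancels pointwise, and $\theta$ has two-sided bounds that depend only on $u\cdot n$. This is a dual form of the equation for the Bernoulli head pressure, which underlies [4, 5]. Adjoint drift equations were used to estimate the head pressure by Frehse and Růžička [11].

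The field $X$ does not vanish on $\Sigma$. We show that the resulting error can be absorbed if an arbitrarily thin porous layer lines the wall. We then realize that layer as a limit of no-slip walls carrying thin hairs. This last step follows the homogenization method of Cioranescu–Murat and Allaire [12, 13]; see [14] for slender bodies. We prove the version we need.

From now on $\nu=1$, which is achieved by replacing $(u,A,f,\beta)$ with $(u/\nu,A/\nu,f/\nu^2,\beta/\nu)$. We write $\omega=\operatorname{curl}u$, so that $(u\cdot\nabla)u=\omega\times u+\nabla|u|^2/2$.

## 2. The multiplier

**Lemma 1.** *Let $u\in H^1(\Omega)$ be solenoidal. Put $a=u\cdot n$ and $J=1+\|u\|_{H^1}$. There is $\theta\in H^1(\Omega)$ such that $X=\theta u+\nabla\theta$ belongs to $W$ and, with $C=C(\Omega)$,*

$$e^{-C\|a\|_{L^4(\Sigma)}}\le\theta\le1,\qquad \|\nabla\theta\|_2\le C\|a\|_{L^4(\Sigma)}. \tag{3}$$

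*For every $\eta\in H^1(\Omega)$,*

$$\int_\Omega\eta^2|\nabla\theta|^2\le4\int_\Omega|\nabla\eta|^2+2\int_\Omega|u||\eta||\nabla\eta|+\int_\Sigma|a|\eta^2, \tag{4}$$

$$\|\theta\eta\|_{H^1}\le CJ^{1/2}\|\eta\|_{H^1},\qquad \|X\|_{H^1}\le CJ^{3/2}. \tag{5}$$

*Finally, almost everywhere in $\Omega$,*

$$\omega\cdot\operatorname{curl}X+(\omega\times u)\cdot X=\theta|\omega|^2. \tag{6}$$

*Proof.* First suppose that $u$ is smooth on $\overline\Omega$. By the Krein–Rutman theorem, the problem

$$-\operatorname{div}(\nabla\theta+\theta u)=\lambda\theta,\qquad \partial_n\theta+a\theta=0$$

has a smooth principal eigenfunction that is positive on $\overline\Omega$. The sign of $a$ is irrelevant, since multiplying the unknown by a suitable positive function makes the Robin coefficient positive. Integration gives $\lambda=0$. Hence

$$\int_\Omega X\cdot\nabla\phi=0\qquad\text{for all }\phi\in W^{1,1}(\Omega). \tag{7}$$

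Put $v=\log\theta$. For a Lipschitz function $G$, take $\phi=\int_1^\theta G'(\log t)t^{-2}dt$ in (7). Since $\operatorname{div}u=0$, this gives

$$\int_\Omega G'(v)|\nabla v|^2=-\int_\Sigma G(v)a.$$

The interior values of $u$ have disappeared from this identity.

Normalize $\theta$ so that $0$ is a median of $v$ on $\Sigma$. For $k\ge0$, let $v_k=(v-k)_+$, and let $\sigma_k$ be the area of $\Sigma\cap\{v>k\}$. Since $v_k$ vanishes on half of $\Sigma$, the trace and Poincaré inequalities give $\|v_k\|_{L^4(\Sigma)}\le C\|\nabla v_k\|_2$. Taking $G(v)=v_k$, we obtain

$$\|\nabla v_k\|_2\le C\|a\|_4\,\sigma_k^{1/2},\qquad \sigma_l\le C\|a\|_4^4(l-k)^{-4}\sigma_k^2\quad(l>k).$$

Stampacchia's iteration gives $\sigma_k=0$ for some $k\le C\|a\|_4$, and then $v_k=0$ in $\Omega$. The same argument applies to $-v$. Thus $\|v\|_\infty+\|\nabla v\|_2\le C\|a\|_4$. Dividing $\theta$ by its maximum proves (3).

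Taking $\phi=\eta^2\theta$ in (7) gives

$$\int_\Omega\eta^2|\nabla\theta|^2+2\theta\eta\nabla\theta\cdot\nabla\eta+\theta^2\eta\,u\cdot\nabla\eta=-\frac12\int_\Sigma a\theta^2\eta^2,$$

which implies (4). By the Sobolev and trace inequalities, the right side of (4) is at most $CJ\|\eta\|_{H^1}^2$. This proves the first bound in (5). The second follows from

$$\operatorname{curl}X=\theta\omega+\nabla\theta\times u$$

and the inequality $\|X\|_{H^1}\le C(\|X\|_2+\|\operatorname{curl}X\|_2)$ on $W$ [15, Ch. I, §3].

For general $u$, approximate in $H^1$ by smooth solenoidal fields. A subsequence of the corresponding pairs $(\theta,X)$ converges weakly in $H^1$, and (3)–(5) pass to the limit. The formula for $\operatorname{curl}X$ still holds. It implies (6), because $\omega\cdot(\nabla\theta\times u)=-(\omega\times u)\cdot\nabla\theta$. ∎

When $u=A+w$ with $w\cdot n=0$, we write

$$X=\theta w+Z,\qquad Z=\theta A+\nabla\theta.$$

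By (3), both $1/\theta$ and $\|Z\|_2$ are bounded in terms of $\Omega$ and $\|A\|_{H^1}$ alone.

## 3. Proof of Theorem B

Let $B=\beta I-2\nabla n$, acting on tangent vectors. By hypothesis $B\ge0$. Integration by parts gives, for $w,\varphi\in W$,

$$\mathfrak a(w,\varphi):=2\int_\Omega\mathbb Dw:\mathbb D\varphi+\int_\Sigma\beta w\cdot\varphi=\int_\Omega\operatorname{curl}w\cdot\operatorname{curl}\varphi+\int_\Sigma Bw\cdot\varphi.$$

The surface $\Sigma$ has a point where both curvatures are positive, so $\beta$ has a positive lower bound on an open piece of $\Sigma$. A rigid motion that vanishes on this piece is zero. By Korn's inequality, $\mathfrak a$ is therefore coercive on $W$.

Let $u=A+w$ be a solution. Constants below depend only on $\Omega$, $\beta$ and bounds for the data. Moving the terms linear in $A$ to the right, we have

$$\int_\Omega\omega\cdot\operatorname{curl}\varphi+(\omega\times u)\cdot\varphi+\int_\Sigma Bw\cdot\varphi=\langle\tilde f,\varphi\rangle,\qquad \|\tilde f\|_{W'}\le C.$$

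Take $\varphi=X$ and use (6):

$$\int_\Omega\theta|\omega|^2+\int_\Sigma\theta Bw\cdot w=\langle\tilde f,X\rangle-\int_\Sigma Bw\cdot Z.$$

The left side is at least $cJ^2-C$. By (5), $\|Z\|_{H^1}\le CJ^{3/2}$, and hence

$$\|Z\|_{L^2(\Sigma)}\le C\|Z\|_2^{1/2}\|Z\|_{H^1}^{1/2}\le CJ^{3/4}.$$

It follows that $J^2\le C(J^{3/2}+J^{7/4})$, so $J\le C$.

Inverting $\mathfrak a$ turns the problem into a fixed point equation for a compact map on $W$, because $L^{3/2}$ embeds compactly in $W'$. Our bound is uniform for the data $(\lambda A,\lambda f)$, $0\le\lambda\le1$. For zero data, multiply the nonlinearity by a parameter in $[0,1]$. Testing with $w$ shows that $w=0$ is then the only solution. The Leray–Schauder degree on a large ball is therefore $1$, and a solution exists. ∎

## 4. Estimates at a no-slip wall

Fix $\delta_0\le1$ so small that the nearest-point projection $\pi$ onto $\Sigma$ is smooth on $\{d<2\delta_0\}$. We also require every set $U=B_r(x)\cap\Omega$, with $x\in\Sigma$ and $r\le\delta_0$, to be star-shaped with respect to a ball of radius $r/10$. The following standard facts hold with uniform constants; see [2].

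- For $w\in H^1_0(\Omega)$, Hardy's inequality $\|w/d\|_2\le C\|\nabla w\|_2$ holds on $\Omega$ and on each collar $\{d<\delta\}$, $\delta\le\delta_0$. Also $\|w\|_{L^6(U)}\le C\|\nabla w\|_{L^2(U)}$.
- (Bogovskiĭ.) Each $g\in L^2(U)$ with mean zero equals $\operatorname{div}Y$ for some $Y\in H^1_0(U)$ with $\|\nabla Y\|_2\le C\|g\|_2$.

Let $M$ be a measurable symmetric matrix field and let $A$ be solenoidal. We consider $u=A+w$, with $w\in V=V(\Omega)$, satisfying the Navier–Stokes–Brinkman equation

$$\int_\Omega\nabla u:\nabla\varphi+(u\cdot\nabla)u\cdot\varphi+Mw\cdot\varphi=\langle f,\varphi\rangle\qquad\text{for all }\varphi\in V. \tag{8}$$

**Proposition 2.** *Given $m,\Lambda\ge1$, there is $K_0=K_0(\Omega,m,\Lambda)\ge1$ with the following property. Suppose that $K\ge K_0$, $0<\delta\le\delta_0$, and*

$$0\le M\le\Lambda Kd^{-2}I\ \text{ in }\Omega,\qquad M\ge Kd^{-2}I\ \text{ on }\{d<\delta\}. \tag{9}$$

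*If $\|A\|_{H^1}\le m$ and $\|f\|_{V'}\le F$, then every solution of (8) satisfies $\|\nabla w\|_2\le C_*(\Omega,m,\Lambda,K,\delta,F)$.*

It will be important that $K_0$ does not depend on $F$.

We prove this together with Theorem C. *Case I* means $M=0$ and $K=\Lambda=1$. *Case II* means that (9) holds with $K\ge1$. Constants $C$ depend only on $\Omega,m,\Lambda$, while constants $C_*$ may also depend on $K,\delta,F$. Define

$$E=1+\int_\Omega|\nabla w|^2+Mw\cdot w,\qquad e(U)=\int_{U\cap\Omega}|\nabla w|^2+K\frac{|w|^2}{d^2}.$$

In both cases $e(\{d<\delta\})\le CE$.

### Step 1. Stopping radii and coverings

For $k>0$ and $x\in\Sigma$, put

$$\ell_k(x)=\max\{r\le\delta:\ r\,e(B_r(x))\le k\}.$$

This function has a positive lower bound. It is $1$-Lipschitz, because $B_{r-|x-y|}(y)\subset B_r(x)$. If $\ell_k(x)<\delta$, equality holds in the defining inequality.

There are finitely many disjoint balls $B_{\rho_i}(y_i)$, with $y_i\in\Sigma$ and $\rho_i=\ell_k(y_i)<\delta$, such that

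$$\int_{\Sigma\cap\{\ell_k<\delta\}}\ell_k^{-3}\le C\sum_i\frac1{\rho_i}=\frac Ck\sum_ie(B_{\rho_i}(y_i))\le\frac Ck\,e(\{d<\delta\}). \tag{10}$$

To find them, go through the dyadic classes of radii from the smallest to the largest. In each class, select a maximal disjoint family that avoids the balls already chosen. If $\ell_k(x)<\delta$, then $B_{\ell_k(x)}(x)$ meets a selected ball with $\rho_i\le2\ell_k(x)$. Hence $\rho_i+|x-y_i|\le5\ell_k(x)$. Now (10) follows from $\int_\Sigma(\rho_i+|x-y_i|)^{-3}\,dS(x)\le C/\rho_i$.

We use two thresholds:

$$\ell=\ell_K,\qquad L=\ell_{K^{3/2}},\qquad S=\int_\Sigma\ell^{-3}\ge|\Sigma|.$$

Functions on $\Sigma$ are extended to the collar by composition with $\pi$.

We also need a Whitney covering. Let $\lambda$ be either $\ell/100$, or $tL$ with $0<t\le1/100$. Choose a maximal disjoint family of balls $B_{r_j/3}(x_j)$, where $x_j\in\Sigma$ and $r_j=\lambda(x_j)$. Since $\lambda$ is $\frac1{100}$-Lipschitz, the following hold:

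- The balls $B_{r_j}(x_j)$ cover $\Sigma$, and the balls $B_{3r_j}(x_j)$ cover $\{d<\lambda\}$.
- The balls $B_{10r_j}(x_j)$ have bounded overlap, and those that intersect have comparable radii.
- On $U_j=B_{6r_j}(x_j)\cap\Omega$, the function $\lambda$ is comparable to $r_j$, and $d<7\lambda$.

Fix smooth functions $0\le\chi_j\le1$, supported in $B_{6r_j}(x_j)$, with $\chi_j=1$ on $B_{3r_j}(x_j)$ and $|\nabla\chi_j|\le C/r_j$.

### Step 2. Cutting off the multiplier

Use the covering with $\lambda=\ell/100$. The definition of $\ell$ gives $r_je(B_{10r_j}(x_j))\le K$. Together with $\|A\|_6\le C$, this yields

$$\int_{B_{10r_j}(x_j)\cap\Omega}|u|^2\le Cr_j,\qquad \|u\|_{L^3(U_j)}\le C\sqrt K.$$

Apply (4) with a cutoff that equals $1$ on $U_j$ and is supported in $B_{10r_j}(x_j)$. Its right side is at most $Cr_j$. Hence $\int_{U_j}|X|^2\le Cr_j$, and

$$T:=\sum_jr_j^{-2}\int_{U_j}|X|^2\le C\sum_jr_j^{-1}\le CS,\qquad e\Big(\bigcup_jU_j\Big)\le CKS. \tag{11}$$

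Put $\zeta_j=\chi_j\prod_{i<j}(1-\chi_i)$ and $\zeta=\sum_j\zeta_j$. Then $0\le\zeta\le1$, $\zeta=1$ on $\{d<\lambda\}$, and $|\nabla\zeta_j|\le C/r_j$.

Since $X\in W$, we have $\int X\cdot\nabla\zeta_j=0$. Let $Y_j\in H^1_0(U_j)$ be the Bogovskiĭ solution of $\operatorname{div}Y_j=X\cdot\nabla\zeta_j$, and put $Y=\sum_jY_j$. Then

$$\varphi=(1-\zeta)X+Y\in V,\qquad \big\||\nabla\zeta||X|\big\|_2^2+\|\nabla Y\|_2^2\le CT.$$

In (8) we may replace $\nabla u:\nabla\varphi$ by $\omega\cdot\operatorname{curl}\varphi$, and $(u\cdot\nabla)u$ by $\omega\times u$. Identity (6) then gives

$$\begin{aligned}\int(1-\zeta)\theta\big(|\omega|^2+Mw\cdot w\big)={}&\langle f,\varphi\rangle+\int\omega\cdot(\nabla\zeta\times X-\operatorname{curl}Y)\\&-\int(\omega\times u+Mw)\cdot Y-\int(1-\zeta)Mw\cdot Z.\end{aligned}$$

Since $\|\operatorname{curl}w\|_2=\|\nabla w\|_2$, the left side is at least $cE-C-Ce(\bigcup_jU_j)$. By (5), the first term on the right is at most $CF(E^{3/4}+T^{1/2})$.

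The next two terms are at most $C(EKT)^{1/2}$. Here we use Hardy's inequality for $Y$, bounded overlap, and

$$\int|\omega||u||Y_j|\le\|\omega\|_{L^2(U_j)}\|u\|_{L^3(U_j)}\|Y_j\|_6.$$

The last term is at most $C(EP)^{1/2}$, where $P=0$ in Case I and $P=K\|(1-\zeta)Z/d\|_2^2$ in Case II. Young's inequality now gives

$$E\le C\Big(1+F^4+e\Big(\bigcup_jU_j\Big)+KT+P\Big). \tag{12}$$

**Proof of Theorem C.** Consider Case I. The indices with $\ell(x_j)<\delta/2$ contribute at most $C\int_{\Sigma\cap\{\ell<\delta\}}\ell^{-3}$ to $T$. By (10), this is at most $Ce(\{d<\delta\})$. The other indices have $r_j\ge\delta/200$, so they contribute at most

$$C\delta^{-2}\int_{\{d<\delta\}}\big(|w|^2+|Z|^2\big)\le Ce(\{d<\delta\})+C\delta^{-2}.$$

The theorem follows from (12) and Hardy's inequality on the collar. ∎

From now on we are in Case II. The function $\eta=(1-\zeta)/d$ vanishes outside $\Omega'=\Omega\setminus\{d<\lambda\}$ and satisfies $|\nabla\eta|\le Cd^{-2}$. Also $\int_{\Omega'}d^{-4}\le CS$. By (4),

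$$P\le CK\int_{\Omega'}\big(d^{-4}+|u|d^{-3}+|A|^2d^{-2}\big).$$

The terms containing $A$ are bounded pointwise by $C(|A|^4+d^{-4})$. Splitting the remaining integral at $d=\delta$ gives

$$\int_{\Omega'}|w|d^{-3}\le C(ES/K)^{1/2}+C_*E^{1/2}.$$

Thus $P\le CKS+C(EKS)^{1/2}+C_*E^{1/2}$. With (11) and (12), this yields

$$E\le CKS+C_*. \tag{13}$$

It remains to bound $KS$ by a small multiple of $E$.

### Step 3. Little energy lies far below the scale $L$

We claim that, for $0<\tau\le10^{-4}$,

$$e(\{d<\tau L\})\le C|\log\tau|^{-1/2}E+C_*E^{1/2}. \tag{14}$$

Now use the covering with $\lambda=tL$, where $t\le1/100$. Put $e_j=e(U_j)$ and $N_j=r_j^{-1}\|w\|_{L^2(U_j)}$, so that $KN_j^2\le Ce_j$. The definition of $L$ gives $r_je_j\le K^{3/2}$. With norms taken on $U_j$, we obtain

$$\|w\|_3^2\le\|w\|_2\|w\|_6\le Cr_je_jK^{-1/2}\le CK,\qquad \|w\|_4^2\le\|w\|_3\|w\|_6\le C(Ke_j)^{1/2}. \tag{15}$$

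Choose $Y_j\in H^1_0(U_j)$ with $\operatorname{div}Y_j=w\cdot\nabla\chi_j$ and $\|\nabla Y_j\|_2\le CN_j$. Test (8) with

$$\varphi=\sum_j(\chi_jw-Y_j)\in V.$$

We have $\|\nabla\varphi\|_2\le CE^{1/2}$ and $\|\varphi\|_2\le CtE^{1/2}$, and hence $\|\varphi\|_3\le C(tE)^{1/2}$. Also $\|(A\cdot\nabla)u+(w\cdot\nabla)A\|_{3/2}\le CE^{1/2}$. All terms containing $A$ or $f$ therefore total at most $Ct^{1/2}E+C_*E^{1/2}$.

The remaining convective terms are

$$\int(w\cdot\nabla)w\cdot(\chi_jw-Y_j)=-\frac12\int|w|^2w\cdot\nabla\chi_j+\int w\otimes w:\nabla Y_j.$$

By (15), each is at most $C(Ke_j)^{1/2}N_j$ in absolute value. The same bound holds for $\int Mw\cdot Y_j$, and for the viscous terms containing $\nabla\chi_j$ or $\nabla Y_j$.

What is left is $\sum_j\int\chi_j(|\nabla w|^2+Mw\cdot w)$, which is at least $e(\{d<tL\})$. Summing with Cauchy–Schwarz, we get

$$e(\{d<tL\})\le C(E\psi(t))^{1/2}+Ct^{1/2}E+C_*E^{1/2},\qquad \psi(t)=\int_{\{d<7tL\}}\frac{K|w|^2}{t^2L^2}.$$

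By Fubini's theorem,

$$\int_0^{1/100}\psi(t)\,\frac{dt}t\le C\int_{\{d<\delta\}}\frac{K|w|^2}{d^2}\le CE.$$

Hence some $t\in[\tau,\sqrt\tau]$ satisfies $\psi(t)\le CE/|\log\tau|$. This choice of $t$ proves (14).

### Step 4. Conclusion

Take the disjoint balls from (10) with $k=K$.

If $\rho_i<\tau L(y_i)/2$, then $B_{\rho_i}(y_i)\cap\Omega\subset\{d<\tau L\}$. The sum of $K/\rho_i=e(B_{\rho_i}(y_i))$ over these indices is therefore bounded by (14).

For every other index, $L\le3\rho_i/\tau$ on $\Sigma\cap B_{\rho_i}(y_i)$. The sum of $K/\rho_i$ over those indices is at most

$$CK\tau^{-3}\int_\Sigma L^{-3}\le C\tau^{-3}\big(K^{-1/2}E+K\delta^{-3}\big),$$

where we used (10) with $k=K^{3/2}$.

Finally, the set $\{\ell=\delta\}$ contributes at most $CK\delta^{-3}$ to $KS$. Substituting these bounds in (13) gives

$$E\le C\big(|\log\tau|^{-1/2}+\tau^{-3}K^{-1/2}\big)E+C_*\big(E^{1/2}+\tau^{-3}\big).$$

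Choose $\tau$, and then $K_0$, so that the coefficient of $E$ on the right is at most $1/2$. These choices depend only on $\Omega,m,\Lambda$. Proposition 2 follows. ∎

## 5. A porous layer as a limit of no-slip walls

**Lemma 3.** *Let $h\in\mathcal H$. Then $V(\Omega_h)$ consists of all solenoidal $w\in H^1(\mathbb R^3)$ that vanish a.e. outside $\Omega_h$. Solenoidal fields in $C_c^\infty(\Omega_h)$ are dense in it.*

*Proof.* Take a smooth compactly supported vector field equal to $\partial_s$ on $\{|s|\le s_0\}$, and let $\Phi_t$ be its flow. For $w$ as in the statement, the fields

$$w_t=\big((\det D\Phi_t)^{-1}D\Phi_t\,w\big)\circ\Phi_t^{-1}$$

are solenoidal. For small $t>0$ they have compact support in $\Omega_h$, and they converge to $w$ in $H^1$ as $t\downarrow0$. Now mollify. ∎

Fix a smooth $h\in\mathcal H$ and $0<\varepsilon<s_0-\|h\|_\infty$. Put $D=\Omega_h$ and $t=s-h(y)$. Fix a smooth function $q_0$ on $(0,\infty)$ that equals $t^{-2}$ near $0$, decreases strictly on $(0,\varepsilon]$, and vanishes on $[\varepsilon,\infty)$.

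Let $q=\kappa q_0$, where $\kappa>0$. Define the smooth positive function $\mathcal J$ by $dS(y)\,ds=\mathcal J\,dx$, and put

$$\mu=2\pi\mathcal Jq(t),\qquad M=\mu\,\big(2I-n(y)\otimes n(y)\big). \tag{16}$$

Both are extended by zero to the rest of $D$.

For small $\rho>0$, choose a maximal $\rho$-separated set $\{y_i\}\subset\Sigma$. Let $\gamma_i$ be the area of the Voronoi cell of $y_i$; it is comparable to $\rho^2$. Regarding $q$ as a decreasing homeomorphism $[0,\varepsilon]\to[0,\infty]$, define

$$g_\rho(y)=\sum_i\gamma_i\log_+\frac{\rho}{2|y-y_i|},\qquad h_\rho=h+q^{-1}(1/g_\rho).$$

The function $h_\rho$ is continuous, and $h\le h_\rho\le h+\varepsilon$. Put $D_\rho=\Omega_{h_\rho}$. Up to a null set, the *hairs* $D\setminus D_\rho$ form the set $\{q(t)g_\rho(y)\ge1\}$.

**Lemma 4.** *As $\rho\to0$, we have $|D\setminus D_\rho|\to0$. For each solenoidal $\varphi\in C_c^\infty(D)$ there are $\varphi_\rho\in V(D_\rho)$ such that*

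$$\varphi_\rho\rightharpoonup\varphi\ \text{ in }H^1,\qquad \limsup_{\rho\to0}\|\nabla\varphi_\rho\|_2\le C_1\|\nabla\varphi\|_2,$$

*with $C_1$ independent of $\varphi$. Moreover, if $w_\rho\in V(D_\rho)$ and $w_\rho\rightharpoonup w$ in $H^1$ along a sequence $\rho\to0$, then*

$$\int\nabla w_\rho:\nabla\varphi_\rho\longrightarrow\int_D\nabla w:\nabla\varphi+Mw\cdot\varphi. \tag{17}$$

*Proof.* We work on an arbitrary compact neighbourhood $Q\subset D$ of $\operatorname{supp}\varphi$. Constants $C$ may depend on $Q$, $q$ and $\varphi$, but not on $\rho$ or $i$.

**A scalar cutoff.** Near the normal segment through $y_i$, write

$$x=y_i-\sigma n(y_i)+z,\qquad z\perp n(y_i),\qquad r=|z|.$$

For a small fixed $c>0$, the tubes $\{r<c\rho,\ |\sigma|<s_0\}$ are disjoint. In the $i$-th tube, $r$ is comparable to $|y-y_i|$.

Fix a smooth nonincreasing function $G$ on $(0,\infty)$ with $G(r)=\log(1/r)$ near $0$ and $G(r)=0$ for $r\ge c/2$. Put $q_i(\sigma)=q(\sigma-h(y_i))$. Define

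$$\xi=\gamma_iq_i(\sigma)G(r/\rho)\ \text{ in the $i$-th tube},\qquad \xi=0\ \text{ elsewhere}.$$

On $Q$, away from the axes, $|\xi-q(t)g_\rho(y)|\le C\rho^2$. So for small $\rho$, within $Q$ and up to null sets,

$$\{\xi\ge1+\rho\}\subset D\setminus D_\rho\subset\{\xi>1-\rho\}. \tag{18}$$

Both $\xi$ and $\partial_\sigma\xi$ tend to zero in $L^2(Q)$. Since $Q$ is arbitrary, this proves $|D\setminus D_\rho|\to0$.

On each cross-section, $\xi$ is monotone in $r$, and $r|\partial_r\xi|$ is bounded by a constant times $\gamma_iq_i$. Hence, with $C_G$ depending only on $G$,

$$\int_{\{a<\xi<b\}}|\nabla_z\xi|^2\,dz\le C_G\,\gamma_iq_i(\sigma)(b-a)\qquad(0\le a<b). \tag{19}$$

Choose a smooth $H$ with $H(\xi)=\xi$ for $\xi\le1-2\rho$ and $H(\xi)=1$ for $\xi\ge1-\rho$, such that $0\le H'\le3$ and $|H''|\le C/\rho$. Put $\eta=H(\xi)$. By (19), $\eta\rightharpoonup0$ in $H^1$ on $Q$.

Suppose that $v_\rho\rightharpoonup v$ in $H^1$, and that each $v_\rho$ is supported in $\operatorname{supp}\varphi$ and vanishes on the hairs. We claim that

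$$\int\nabla v_\rho\cdot\nabla\eta\longrightarrow-\int\mu v. \tag{20}$$

By (18), and by (19) on $\{1-2\rho<\xi<1+\rho\}$, the left side equals $\int\nabla_zv_\rho\cdot\nabla_z\xi+o(1)$. On almost every cross-section with $q_i>0$, the function $v_\rho$ vanishes near the axis. Integration by parts therefore turns this integral into $-\int v_\rho\Delta_z\xi$, with the Laplacian taken off the axes.

This Laplacian is uniformly bounded on $Q$, and its integral over a cross-section is $2\pi\gamma_iq_i(\sigma)$. Since $\sum_i\gamma_i\delta_{y_i}\rightharpoonup dS$, it converges weakly-$*$ to $\mu$. As $v_\rho\to v$ in $L^2$, (20) follows.

**A solenoidal cutoff.** In each tube, split $\varphi=\varphi_\perp+\varphi_\parallel$ relative to the axis, and put

$$b(z,\sigma)=\int_0^1\big(\varphi_\perp(\vartheta z,\sigma)+\vartheta\varphi_\parallel(\vartheta z,\sigma)\big)\,d\vartheta.$$

Direct differentiation, using $\operatorname{div}\varphi=0$, gives $\operatorname{curl}(b\times z)=\varphi$. Define

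$$\varphi_\rho=\varphi-\operatorname{curl}(\eta\,b\times z).$$

For small $\rho$ this field is supported in $Q$. It is solenoidal, and it vanishes on the hairs by (18).

Put $\alpha=-r\partial_r\eta$, and let $b_\sigma$ be the axial component of $b$. Then

$$\varphi-\varphi_\rho=\eta\varphi-\alpha b+\alpha(b\cdot z)\frac z{r^2}-b_\sigma z\,\partial_\sigma\eta. \tag{21}$$

The definitions give

$$|\alpha|+|z\,\partial_\sigma\eta|\le C\rho^2,\qquad |\nabla\alpha|+|\nabla(z\,\partial_\sigma\eta)|\le C\rho\big(1+G(r/\rho)+|\nabla\xi|1_{\{\xi<1\}}\big).$$

Thus $\alpha$ and $z\,\partial_\sigma\eta$ tend to zero in $H^1$. By (21), $\varphi_\rho\rightharpoonup\varphi$ in $H^1$; the axes are removable because they have codimension two. Lemma 3 gives $\varphi_\rho\in V(D_\rho)$.

Now take the curl of (21). Off the axes, $z/r^2$ is curl-free. Also $\nabla(b\cdot z)=\varphi_\perp+O(r)$ and $\nabla_z\eta=-\alpha z/r^2$. With $\tilde\varphi=(2I-n\otimes n)\varphi$, we obtain, in $L^2$,

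$$\operatorname{curl}(\varphi-\varphi_\rho)=\nabla\eta\times(\varphi+\varphi_\perp)+o(1)=\operatorname{curl}(\eta\tilde\varphi)+o(1). \tag{22}$$

The gradient and the curl of a solenoidal field on $\mathbb R^3$ have equal $L^2$ norms. So (19) and (22) give

$$\limsup_{\rho\to0}\|\nabla(\varphi-\varphi_\rho)\|_2^2\le36\,C_G\int\mu|\varphi|^2.$$

Hardy's inequality in $D$ now supplies a constant $C_1$ independent of $\varphi$.

Finally, since $\operatorname{div}w_\rho=0$, (22) gives

$$\int\nabla w_\rho:\nabla(\varphi_\rho-\varphi)=-\int\nabla w_\rho:\nabla(\eta\tilde\varphi)+o(1)=-\int\nabla(w_\rho\cdot\tilde\varphi)\cdot\nabla\eta+o(1).$$

Here $n$ may be extended smoothly beyond the collar $\{|s|\le s_0\}$, outside of which $\eta=0$. By (20), the last expression tends to $\int\mu\,w\cdot\tilde\varphi=\int Mw\cdot\varphi$. This proves (17). ∎

## 6. Proof of Theorem A

Fix $m\ge1$. For $R>0$, call $h\in\mathcal H$ *$R$-good* if no weak solution of (1) in $\Omega_h$, with $\|A\|_{H^1}\le m$ and $\|f\|_{H^{-1}}\le m$, satisfies $\|u-A\|_{L^4}=R$. Let $\mathcal G_m$ be the set of $h$ that are $R$-good for some $R$.

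Testing with $w=u-A$ shows that any solution with such data and $\|w\|_4=R$ satisfies

$$\|w\|_{H^1}\le C(m,R), \tag{23}$$

uniformly in $h$.

**Existence for $h\in\mathcal G_m$.** For $w\in L^4(\Omega_h)$ and $0\le\lambda\le1$, define $\mathcal T_\lambda w\in V(\Omega_h)$ by

$$\int\nabla\mathcal T_\lambda w:\nabla\varphi=\int\big[(w+\lambda A)\otimes(w+\lambda A)-\lambda\nabla A\big]:\nabla\varphi+\lambda\langle f,\varphi\rangle$$

for all $\varphi\in V(\Omega_h)$. This is a compact homotopy on $L^4$. Its fixed points give solutions with data $(\lambda A,\lambda f)$, so none lies on the sphere of radius $R$.

For $0\le\sigma\le1$, the only fixed point of $\sigma\mathcal T_0$ is zero. Hence $I-\mathcal T_1$ has degree $1$ on the ball of radius $R$, and (1) has a solution.

**The set $\mathcal G_m$ is open.** Fix $R$, and let $h_k\to h$ in $\mathcal H$ with no $h_k$ being $R$-good. Choose corresponding $w_k,A_k,f_k$, and extend $w_k$ by zero. By (23), a subsequence converges weakly to some $w,A,f$. The convergence of $w_k$ and $A_k$ is strong in $L^4_{\rm loc}$, so $\|w\|_4=R$. The limit data have norms at most $m$, and $\operatorname{div}A=0$ in $\Omega_h$.

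The field $w$ vanishes outside $\overline{\Omega_h}$, and $\partial\Omega_h$ is a null set. Lemma 3 therefore gives $w\in V(\Omega_h)$. Each solenoidal $\varphi\in C_c^\infty(\Omega_h)$ is an admissible test field for large $k$. Passing to the limit and using the density in Lemma 3, we see that $A+w$ solves (1). Thus $h$ is not $R$-good. The $R$-good functions therefore form an open set, and so does their union $\mathcal G_m$.

**The set $\mathcal G_m$ is dense.** Take a smooth $h\in\mathcal H$ and a small $\varepsilon>0$, and use the construction of Section 5. On $\{0<t<\varepsilon\}$, the depth $t$ is comparable to the distance from $\partial D$. Hence there are $c,\Lambda,\delta>0$, independent of $\kappa$, such that the matrix (16) satisfies (9) in $D$ with $K=c\kappa$. Fix $\kappa$ so that $K\ge K_0(D,m,\Lambda)$. This also fixes the constant $C_1$ of Lemma 4.

Suppose that, for some $R$ and some sequence $\rho\to0$, no $h_\rho$ is $R$-good. Choose corresponding $w_\rho,A_\rho,f_\rho$, and pass to weak limits $w,A$ as above. Then $w\in V(D)$, $\|w\|_4=R$ and $\|A\|_{H^1}\le m$. Since $|D\setminus D_\rho|\to0$, we have $\operatorname{div}A=0$ in $D$.

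Put $u=A+w$, and test the equation in $D_\rho$ with $\varphi_\rho$. By (17) and strong $L^4$ convergence,

$$\int_D\nabla u:\nabla\varphi-u\otimes u:\nabla\varphi+Mw\cdot\varphi=\int_D\nabla A:\nabla\varphi+\lim_{\rho\to0}\Big(\langle f_\rho,\varphi_\rho\rangle-\int\nabla A_\rho:\nabla\varphi_\rho\Big).$$

The right side is at most $F\|\nabla\varphi\|_2$ in absolute value, where $F=C(D)\,m(1+C_1)$ does not depend on $R$. By density and Hardy's inequality, $w$ solves (8) in $D$ with a force of norm at most $F$. Proposition 2 now gives $R=\|w\|_4\le R_*$, with $R_*$ independent of $R$.

Consequently $h_\rho$ is $(R_*+1)$-good for all sufficiently small $\rho$. Since $\|h_\rho-h\|_\infty\le\varepsilon$ and smooth functions are dense in $\mathcal H$, the set $\mathcal G_m$ is dense. This proves part 2.

By Baire's theorem, $\bigcap_{m\in\mathbb N}\mathcal G_m$ is a dense $G_\delta$ subset of $\mathcal H$. For $h$ in this set, (1) is solvable for every viscosity and all data. This proves part 1. ∎

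## References

1. J. Leray, *Étude de diverses équations intégrales non linéaires et de quelques problèmes que pose l'hydrodynamique*, J. Math. Pures Appl. 12 (1933), 1–82.
2. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.
3. H. Kozono and T. Yanagisawa, *Leray's problem on the stationary Navier–Stokes equations with inhomogeneous boundary data*, Math. Z. 262 (2009), 27–39.
4. M. Korobkov, K. Pileckas and R. Russo, *The existence theorem for steady Navier–Stokes equations in the axially symmetric case*, arXiv:1110.6301.
5. M. Korobkov, K. Pileckas and R. Russo, *Solution of Leray's problem for stationary Navier–Stokes equations in plane and axially symmetric spatial domains*, Ann. of Math. 181 (2015), 769–807.
6. Z. Zhang, *Leray's problem for the stationary Navier–Stokes equations with low-regularity data in planar and three-dimensional axisymmetric Lipschitz domains*, arXiv:2611.29707.
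7. M. Korobkov, K. Pileckas, V. Pukhnachev and R. Russo, *The flux problem for the Navier–Stokes equations*, Russian Math. Surveys 69 (2014), 1065–1122.
8. M. Korobkov, K. Pileckas and R. Russo, *The Steady Navier–Stokes System: Basics of the Theory and the Leray Problem*, Birkhäuser, 2024.
9. G. P. Galdi and T. Yamamoto, *Existence theorems for the steady-state Navier–Stokes equations with nonhomogeneous slip boundary conditions in two-dimensional multiply-connected bounded domains*, arXiv:2403.00164.
10. T. Kato, *Remarks on zero viscosity limit for nonstationary Navier–Stokes flows with boundary*, in Seminar on Nonlinear Partial Differential Equations, Springer, 1984, 85–98.
11. J. Frehse and M. Růžička, *Regularity for the stationary Navier–Stokes equations in bounded domains*, Arch. Rational Mech. Anal. 128 (1994), 361–380.
12. D. Cioranescu and F. Murat, *A strange term coming from nowhere*, in Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 1997, 45–93.
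13. G. Allaire, *Homogenization of the Navier–Stokes equations in open sets perforated with tiny holes I*, Arch. Rational Mech. Anal. 113 (1991), 209–259.
14. P. Hadré and R. M. Höfer, *Homogenization of the Stokes equations with slender bodies*, arXiv:2610.31480.
15. V. Girault and P.-A. Raviart, *Finite Element Methods for Navier–Stokes Equations*, Springer, 1986.
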